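\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cp}{\mathcal P}
\newcommand{\cu}{\mathcal U}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem*{Question}{Question}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[Proposition]{Definition}

\begin{document}

\title[Geometry of equilibrium states under specification]{Geometry of equilibrium states under specification and the problem of exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every expansive homeomorphism of a compact metric space with the specification property, the equilibrium state of any Bowen potential lifts to a Gibbs-Markov-Young structure with exponential tails. These measures are therefore Bernoulli. For H\"older potentials they have exponential decay of correlations and satisfy the central limit theorem, and the pressure is analytic. No smooth, symbolic or local product structure is assumed.
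\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Background and main definitions}
There are two classical routes to the equilibrium states of a hyperbolic system. The first goes through a Markov partition. It gives uniqueness, the Bernoulli property, exponential decay of correlations, limit theorems and analyticity of the pressure. The second, found by Bowen in 1974 \cite{Bow}, starts from two topological axioms, \emph{expansivity} and \emph{specification}. It applies more widely but has given less: uniqueness and the Gibbs property \cite{Bow,HR}, to which Ledrappier added the K-property \cite{Led}. The surveys \cite{CP,CT} compare the two approaches. The gap between them is the following problem.

\begin{Question}
Do Bowen's axioms alone imply that equilibrium states lift to towers with exponential tails, and so have the statistical properties known for systems with Markov partitions?
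\end{Question}

The answer is known to be positive in the presence of more structure. Expansive factors of subshifts of finite type have Markov partitions \cite{Fri}. For smooth diffeomorphisms there are criteria based on Pesin theory \cite{BCS,LY}. The closest earlier result is due to Climenhaga \cite{Cli}, who answered the question for \emph{subshifts}, building on Bertrand's theorem that a subshift with specification has a synchronizing word \cite{Ber}. On general compact metric spaces there are central limit theorems for measures carried by periodic orbits \cite{DSZ}, but to our knowledge the question has remained open, even for the measure of maximal entropy.

In this paper we give a positive answer. We use the method of \emph{satellites}, which Alves, Dias and Luzzatto \cite{ADL} introduced to construct induced Markov maps for expanding absolutely continuous measures of smooth maps.

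Let $f:X\to X$ be a homeomorphism of a compact metric space. For an interval $J$ write
\[
d_J(x,y)=\sup\{d(f^ix,f^iy): i\in J\cap\ZZ\}.
\]
Recall that $f$ is \emph{expansive} if $d_{\ZZ}(x,y)$ is bounded away from zero for $x\ne y$. By a theorem of Fathi \cite{Fat}, there are then a compatible metric $d$ and constants $0<\lambda<1$, $\epsilon_0>0$ with
\[
\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}\ge\min\{\lambda^{-1}d(x,y),\epsilon_0\}.
\]
We always use this metric, rescaled so that $\epsilon_0>1$. An induction shows that, for $\eta\le 1$ and integer or infinite endpoints $a\le i\le b$,
\begin{equation}\label{hyp}
d_{[a,b]}(x,y)\le\eta\quad\Longrightarrow\quad d(f^ix,f^iy)\le\eta\,\lambda^{\min\{i-a,\,b-i\}}.
\end{equation}
In particular $d_\ZZ(x,y)\le1$ implies $x=y$.

\begin{Definition}
The map $f$ has \emph{specification} if for every $\eta>0$ there is $\tau(\eta)\ge1$ with the following property. Given points $x_1,\dots,x_k$ and integer intervals $[a_j,b_j]$ with $a_{j+1}-b_j\ge\tau(\eta)$, some $z$ satisfies $d_{[a_j,b_j]}(z,x_j)\le\eta$ for all $j$.
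\end{Definition}

\begin{Definition}
Let $S_n\varphi=\sum_{i=0}^{n-1}\varphi\circ f^i$. A continuous function $\varphi$ is a \emph{Bowen potential} if $|S_n\varphi(x)-S_n\varphi(y)|$ is bounded over all $n,x,y$ with $d_{[0,n]}(x,y)\le1$. It is \emph{H\"older} if there are $C>0$ and $\alpha<1$ such that $|\varphi(x)-\varphi(y)|\le C\alpha^n$ whenever $d_{[-n,n]}(x,y)\le1$.
\end{Definition}

By \eqref{hyp} and compactness, these classes are unchanged if closeness of orbits is measured with any compatible metric at any small scale. H\"older functions are Bowen potentials. They include all functions that are H\"older continuous for $d$, and the usual H\"older functions when $X$ is a subshift or a hyperbolic set.

We denote by $P(\varphi)$ the topological pressure, and write $A\asymp B$ when $A/B$ is bounded above and below by positive constants. We use Bowen's theorem in the following form; see \cite{Bow}, \cite[\S20.3]{KH} and \cite{CT}. \emph{If $f$ is expansive with specification and $\varphi$ is a Bowen potential, then exactly one invariant probability $\mu_\varphi$ satisfies $h_{\mu_\varphi}(f)+\int\varphi\,d\mu_\varphi=P(\varphi)$. For each small $\eta>0$ it has the Gibbs property}
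\[
\mu_\varphi\{y:d_{[0,n]}(x,y)\le\eta\}\asymp e^{S_n\varphi(x)-nP(\varphi)}.
\]
By \cite{Led}, $\mu_\varphi$ is ergodic for every power of $f$.

\begin{Definition}\label{d.gmy}
An \emph{inducing scheme} consists of a finite or countable set $I$, integers $R_i\ge1$ for $i\in I$, and a map $\pi:I^\ZZ\to X$ with the following properties, where $\sigma$ is the shift and $R(\omega)=R_{\omega_0}$:
\begin{enumerate}
\item[i)] $f^{R(\omega)}(\pi\omega)=\pi(\sigma\omega)$, and the sets $\pi\{\omega_0=i\}$ are pairwise disjoint;
\item[ii)] $d_{[0,R(\omega)]}(\pi\omega,\pi\omega')\le1$ whenever $\omega_0=\omega_0'$.
\end{enumerate}
It is a \emph{Gibbs-Markov-Young (GMY) structure} for $\varphi$ if there is a $\sigma$-invariant probability $\nu$ such that, uniformly in $\omega$ and $k$,
\begin{enumerate}
\item[iii)] $\nu[\omega_0\dots\omega_{k-1}]\asymp e^{S_{t}\varphi(\pi\omega)-tP(\varphi)}$, where $t=R_{\omega_0}+\dots+R_{\omega_{k-1}}$.
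\end{enumerate}
It has \emph{exponential tails} if $\nu\{R>n\}\le C\theta^n$ for some $C>0$ and $\theta<1$. A measure $\mu$ \emph{lifts} to it if
\begin{equation}\label{lift}
\mu=\frac1{\int R\,d\nu}\sum_{j\ge0}f^j_*\pi_*\big(\nu|\{R>j\}\big).
\end{equation}
\end{Definition}

This is the symbolic form of the structures of Young \cite{Y1,Y2}. By ii) and \eqref{hyp}, the map $\pi$ is continuous, and points with the same future (or past) symbols approach each other exponentially fast in the future (or past).

\subsection{Geometry of equilibrium states}
In all three theorems, $f$ is an expansive homeomorphism of a compact metric space with the specification property.

\begin{theorem}\label{t.tower}
For every Bowen potential $\varphi$, the measure $\mu_\varphi$ lifts to a GMY structure for $\varphi$ with exponential tails. Given countably many Bowen potentials, a single inducing scheme can be chosen to work for all of them.
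\end{theorem}

\begin{theorem}\label{t.bern}
For every Bowen potential $\varphi$, the system $(f,\mu_\varphi)$ is isomorphic to a Bernoulli shift.
\end{theorem}

\begin{theorem}\label{t.stat}
Let $\varphi,\psi,\psi'$ be H\"older and let $\mu=\mu_\varphi$.
\begin{enumerate}
\item There are $C>0$ and $\theta<1$ such that, for all $n\ge0$,
\[
\Big|\int\psi\cdot\psi'\circ f^n\,d\mu-\int\psi\,d\mu\int\psi'\,d\mu\Big|\le C\theta^n .
\]
\item Under $\mu$, the sequence $n^{-1/2}(S_n\psi-n\int\psi\,d\mu)$ converges in distribution to a centred, possibly degenerate, normal law.
\item The function $t\mapsto P(\varphi+t\psi)$ is real analytic on $\mathbb R$.
\end{enumerate}
\end{theorem}

\subsection{GMY structure implies the statistical properties}\label{s.conseq}
We first deduce Theorems \ref{t.bern} and \ref{t.stat} from Theorem \ref{t.tower}. This part uses standard arguments.

Properties i) and iii) give
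\begin{equation}\label{quasi}
\nu[\mathbf{ij}]\asymp\nu[\mathbf i]\,\nu[\mathbf j]
\end{equation}
for all words $\mathbf i,\mathbf j$. So every invariant set $A$ of the one-sided shift satisfies $\nu(B\cap A)\ge c\,\nu(B)\nu(A)$ for all cylinders $B$, and hence for all Borel sets $B$. Taking $B=A^c$ shows that $\nu$ is ergodic.

Let $\hat f$ be the tower map on $\{(\omega,\ell):0\le\ell<R(\omega)\}$, and let $\hat\nu$ be its ergodic invariant probability obtained from $\nu$. By \eqref{lift}, the map $\hat\pi(\omega,\ell)=f^\ell(\pi\omega)$ is a factor map onto $(f,\mu)$. Since $\mu$ is ergodic for $f^q$, the normalized restriction of $\hat\nu$ to any $\hat f^q$-invariant set of positive measure also projects to $\mu$. Put $Y(\omega,\ell)=(\omega_0,\ell)$ and $Y_n=Y\circ\hat f^n$. This process generates the tower.

\begin{proof}[Proof of Theorem \ref{t.bern}]
We use a theorem of Berbee \cite{Bee}; see \cite[Section 4]{Bra}. Suppose that, for a stationary ergodic process, the joint law of past and future is not singular with respect to the product of their laws. Then the space splits into finitely many, say $q$, cyclically permuted sets, on each of which the process of consecutive $q$-blocks is weak Bernoulli.

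The event $\{\ell=0\}$ is determined by $(Y_n)_{n<0}$, and also by $(Y_n)_{n\ge0}$. On this event the joint law is comparable to the product law, by \eqref{quasi}. So Berbee's theorem applies. By Ornstein's theory \cite{Orn}, weak Bernoulli processes are Bernoulli, and so are increasing limits, factors and roots of Bernoulli systems. Therefore $(f^q,\mu)$ is Bernoulli, and then so is $(f,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.stat}]
By ii), the function $\Phi(\omega)=S_{R(\omega)}\varphi(\pi\omega)-R(\omega)P(\varphi)$ varies by at most $C\alpha^k$ over sequences that agree on $[-k,k]$. By Sinai's lemma it is cohomologous, through a bounded function, to a H\"older potential $\Phi^+$ on $I^\NN$. By iii), $\Phi^+$ is summable and $\nu$ is an invariant Gibbs measure for it. Such a measure is unique, the logarithm of its Jacobian is H\"older, and the transfer operator has a spectral gap on bounded H\"older functions \cite{MU,Sar}. So the one-sided process $(Y_n)_{n\ge0}$ is a tower in the sense of \cite{Y2}, with exponential tails.

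For the first two items we may assume that $q=\gcd\{R_i\}$ equals $1$. Otherwise we restrict $\hat f^q$ to the levels divisible by $q$, and use the observables $\psi'\circ f^j$, $0\le j<q$, and $S_q\psi$. By \cite[Theorems 3 and 4]{Y2}, bounded H\"older functions $u$ on the one-sided tower satisfy the central limit theorem, and their correlations with bounded functions $v$ are at most $C\|u\|\,\|v\|_\infty\theta^n$.

By ii), the function $\psi\circ\hat\pi\circ\hat f^k$ is uniformly within $C\alpha^k$ of a function of $Y_0,\dots,Y_{2k}$. The H\"older norm of the latter is at most $Ce^{Ck}$. The same holds for $\psi'$. The correlation in the first item is thus at most $C\alpha^k+Ce^{Ck}\theta^n$, and we take $k$ to be a small multiple of $n$. The second item follows because, by Sinai's lemma on the tower, $\psi\circ\hat\pi$ differs from a one-sided bounded H\"older function by the coboundary of a bounded function.

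Since $\varphi$ is arbitrary, it is enough to prove the third item near $t=0$. Choose one inducing scheme for all $\varphi+t\psi$ with $t$ rational. Let $p(t,s)$ be the pressure of $S_R(\varphi+t\psi)\circ\pi-sR$ on the full shift. By iii), we have $p(t,P(\varphi+t\psi))=0$ for rational $t$. The exponential tails for $\varphi$ imply that the transfer operators of the corresponding one-sided potentials depend holomorphically on $(t,s)$ near $(0,P(\varphi))$. By the spectral gap, $p$ is analytic there, with $\partial_sp(0,P(\varphi))=-\int R\,d\nu\ne0$. The implicit function theorem and the continuity of $t\mapsto P(\varphi+t\psi)$ finish the proof.
\end{proof}

\subsection{Technical remarks and overview of the paper}
The rest of the paper proves Theorem \ref{t.tower}. In \cite{ADL} one fixes a ball $\Delta$ and selects, at each time, a maximal disjoint family of small copies of $\Delta$. A point which has a hyperbolic time but has not been covered must be a \emph{satellite} of a selected copy, or of the complement of $\Delta$. The measure of the satellites is charged to the selected copies, which are disjoint. This gives integrable return times.

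We keep this algorithm and this accounting. Under specification every time is as good as a hyperbolic time, and the accounting then gives exponential tails through a short renewal inequality. For exponential tails in smooth settings, see \cite{Gou,AL}.

The main difficulty is to bound the satellites of one copy. In \cite{ADL} they lie in a thin annulus. In a subshift, a synchronizing word allows one to take copies that are open and closed. In our setting, the topological version of Bertrand's argument gives only a compact set of positive measure with a product structure (Lemma \ref{l.glue}). We have to allow for copies of $\Delta$ with empty interior.

Section \ref{s.cont} deals with this. We show there that an orbit which is shadowed for $n$ steps from a fixed local unstable set can be shadowed from it for $2n$ steps, outside an exponentially small family. The statement is close in spirit to Buzzi's entropy gap for constraints in subshifts \cite{Buz}. Its proof combines Misiurewicz's argument for the variational principle with Pinsker's inequality. In Section \ref{s.domain} we choose $\Delta$ and estimate its boundary. The reference measure is a Carath\'eodory measure of the kind used in \cite{CPZ}. Section \ref{s.markov} contains the construction.

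\section{Gluing and continuation of orbits}\label{s.cont}

Fix a Bowen potential $\varphi$, and subtract a constant so that $P(\varphi)=0$. Put $\mu=\mu_\varphi$, $w_n=e^{S_n\varphi}$ and
\[
B_n(x,\eta)=\{y:d_{[0,n]}(x,y)\le\eta\},
\]
\[
W^u_\eta(x)=\{y:d_{(-\infty,0]}(x,y)\le\eta\},\qquad W^s_\eta(x)=\{y:d_{[0,\infty)}(x,y)\le\eta\}.
\]
For a set $E$, we let $W^u_\eta(E)$ and $W^s_\eta(E)$ be the corresponding unions over $x\in E$. A set is \emph{$(n,\eta)$-separated} if $d_{[0,n]}>\eta$ for any two of its points. The constants $C,c>0$ and $\theta<1$ may change from line to line. Throughout,
\[
\delta=\frac{1-\lambda}{100}\quad\text{and}\quad\tau=\tau(\delta).
\]

For each fixed $0<\eta\le1$ we have
\begin{equation}\label{gibbs}
w_n(y)\asymp w_n(x)\ \text{ for } y\in B_n(x,1),\qquad \mu(B_n(x,\eta))\asymp w_n(x).
\end{equation}
The Gibbs property extends to all these scales because, by \eqref{hyp}, $f^LB_{n+2L}(f^{-L}x,1)\subset B_n(x,\eta)$ when $\lambda^L\le\eta$. In particular $\mu$ has full support. If $n\ge k$ and $F\subset B_k(x,1/2)$ is $(n,\delta)$-separated, then the balls $B_n(y,\delta/2)$, $y\in F$, are disjoint subsets of $B_k(x,1)$. Hence
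\begin{equation}\label{sep}
\sum_{y\in F}w_n(y)\le Cw_k(x).
\end{equation}
Specification and compactness give
\begin{equation}\label{spec}
W^u_\eta(x)\cap f^{-\tau(\eta)}W^s_\eta(y)\ne\emptyset\quad\text{for all }x,y\in X.
\end{equation}

\begin{Definition}\label{d.En}
Fix $p\in X$ and let $W=W^u_\delta(p)$. We denote by $E_n$ the set of $y\in X$ for which there is $x\in W$ such that $d_{[0,n]}(x,y)\le1/4$ but no $\tilde x\in X$ satisfies
\begin{equation}\label{cont}
d_{(-\infty,n/2]}(\tilde x,x)\le6\delta\quad\text{and}\quad d_{[n/2,2n]}(\tilde x,y)\le6\delta .
\end{equation}
\end{Definition}

The goal of this section is the following estimate.

\begin{Proposition}\label{p.cont}
There are $C>0$ and $\theta<1$ such that every $(2n,\delta)$-separated set $F\subset E_n$ satisfies $\sum_{y\in F}w_{2n}(y)\le C\theta^n$.
\end{Proposition}

We need three lemmas. The first says that, on an open set of pairs $(x,y)$, the connecting orbit in \eqref{spec} can be taken to be always nearly the same.

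\begin{Lemma}\label{l.glue}
There are nonempty open sets $U,V$, a closed set $Q$ of $d_{[0,\tau]}$-diameter at most $\delta$, and a continuous map $\langle\cdot,\cdot\rangle:U\times V\to Q$, all independent of $\varphi$, such that
\[
\langle x,y\rangle\in W^u_\delta(x)\quad\text{and}\quad f^\tau\langle x,y\rangle\in W^s_\delta(y).
\]
If $U_0\subset U$ and $V_0\subset V$ are closed balls of positive radius, then the compact set $\Gamma=\langle U_0,V_0\rangle$ has $\mu(\Gamma)>0$.
\end{Lemma}

\begin{proof}
Cover $X$ by finitely many closed sets $Q$ of $d_{[0,\tau]}$-diameter at most $\delta$. For each of them, the set of pairs $(x,y)$ with $Q\cap W^u_\delta(x)\cap f^{-\tau}W^s_\delta(y)\ne\emptyset$ is closed. By \eqref{spec} these sets cover $X\times X$, so one of them contains a nonempty open product $U\times V$. Two points of the intersection are within $2\delta$ at all times, so it consists of a single point $\langle x,y\rangle$. This map has a closed graph and is therefore continuous.

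Let $F^-\subset f^{-n}U_0$ and $F^+\subset V_0$ be maximal $(n,3\delta)$-separated sets. The balls $B_n(\cdot,3\delta)$ around their points cover $f^{-n}U_0$ and $V_0$. So \eqref{gibbs} gives $\sum_{F^\pm}w_n\ge c$. The points $f^{-n}\langle f^nx,y\rangle$, for $(x,y)\in F^-\times F^+$, are $(2n+\tau,\delta)$-separated, and their weights $w_{2n+\tau}$ are at least $c\,w_n(x)w_n(y)$. The union of the disjoint balls $B_{2n+\tau}(\cdot,\delta/2)$ around them therefore has measure at least $c>0$, independently of $n$. By \eqref{hyp}, the image of this union under $f^n$ lies within distance $\lambda^n$ of $\Gamma$. Letting $n\to\infty$ gives $\mu(\Gamma)\ge c$.
\end{proof}

We fix $U,V,Q,U_0,V_0$ from now on. For a partition $\cp$ write $\cp_a^b=\bigvee_{i=a}^bf^{-i}\cp$. We call a sequence of probabilities $\rho_n$, indexed by an infinite set of integers, \emph{spread} if
\[
\rho_n(B_n(x,\delta))\le e^{o(n)}w_n(x)\quad\text{uniformly in }x.
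\]

\begin{Lemma}\label{l.spread}
If $(\rho_n)$ is spread, then $\mu_n=\frac1n\sum_{t=0}^{n-1}f^t_*\rho_n$ converges weakly to $\mu$. Moreover, $\liminf\frac1nH_{\rho_n}(\cp_0^n)\ge h_\mu(f)$ for every finite partition $\cp$ of diameter at most $\delta$.
\end{Lemma}

\begin{proof}
The atom $\cp_0^n(x)$ lies in $B_n(x,\delta)$. Taking logarithms and integrating gives
\begin{equation}\label{free}
\frac1nH_{\rho_n}(\cp_0^n)+\int\varphi\,d\mu_n\ge-o(1).
\end{equation}
Let $\mu'$ be the limit of a subsequence of $(\mu_n)$, and choose $\cp$ with $\mu'$-null boundaries. By Misiurewicz's argument \cite[proof of Theorem 9.10]{Wal}, we have $\limsup\frac1nH_{\rho_n}(\cp_0^n)\le h_{\mu'}(f)$ along this subsequence. So $\mu'$ is an equilibrium state, and $\mu'=\mu$. The second claim now follows from \eqref{free} and $h_\mu(f)=-\int\varphi\,d\mu$.
\end{proof}

The next lemma is the central step. Informally, if an orbit of a spread family comes close to a place from which one can turn into $U$, then usually some member of the family with the same history does turn into $U$.

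\begin{Lemma}\label{l.branch}
Let $(\rho_n)$ be spread, with each $\rho_n$ finitely supported. Call $(x,t)$ \emph{blocked} if there is no $x'\in\supp\rho_n$ with $d_{[0,t]}(x,x')\le4\delta$ and $f^tx'\in U$. Let $\beta$ be a weak limit point of
\[
\beta_n=\frac1n\sum_{t=0}^{n-1}f^t_*\big(\rho_n|\{x:(x,t)\text{ is blocked}\}\big).
\]
Then $\beta(W^u_\delta(U_0))=0$.
\end{Lemma}

\begin{proof}
Pass to a subsequence along which $\beta_n\to\beta$. By Lemma \ref{l.spread}, $\beta\le\mu$. Choose $0<\eta\le\delta$ so that the closed $2\eta$-neighbourhood of $U_0$ lies in $U$.

For any centre $x$ and almost every radius $r$, we have $\mu\{y:|d(x,y)-r|\le s\}=O(s)$, since monotone functions are differentiable almost everywhere. Let $\cp$ be generated by a finite cover of $X$ by balls with such radii, all smaller than $\eta/2$. Its atoms have diameter at most $\eta$ and $\mu$-null boundaries. By \eqref{hyp} and the Borel-Cantelli lemma, for $\mu$-almost every $z$ there is $k$ such that
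\begin{equation}\label{past}
\cp(f^{-i}x)=\cp(f^{-i}z)\quad\text{for all }x\in W^u_1(z)\text{ and }i>k.
\end{equation}

Suppose that the conclusion fails. Then there are an integer $k$, an atom $a$ of $\cp_{-k}^0$, and a Borel set $G_0\subset a\cap W^u_\delta(U_0)$ with $\beta(G_0)>0$, whose points all satisfy \eqref{past} with this $k$. Let $b$ be the union of those atoms $a'\subset U$ of $\cp_{-k}^0$ for which $d_{[-k,0]}\le4\delta$ on $a\times a'$. Put
\[
\gamma=\mu\big(b\,\big|\,\cp_{-\infty}^{-k-1}\big),
\]
choosing a version that is a Borel function of the itinerary before time $-k$.

\medskip
\noindent{\sc Claim:} $\int_a\gamma\,d\beta=0$.
\medskip

Fix $L\ge1$. Choose $x$ with law $\rho_n$ and, independently, $t$ uniformly in $\{0,\dots,n-1\}$. Then $Z=f^tx$ has law $\mu_n$. Consider the random variables
\[
A=\cp_{-k}^0(Z),\qquad B=\cp_{-k-L}^{-k-1}(Z),\qquad \Pi=\big(t,\ \cp_{-k-L}^{t-k-1}(x)\big).
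\]
Note that $B$ is a function of $\Pi$. With $H_t=H_{\rho_n}(\cp_{-k-L}^t)$, the chain rule gives
\[
H(A|\Pi)=\frac1n\sum_{t=0}^{n-1}(H_t-H_{t-k-1})=\frac{k+1}nH_{\rho_n}(\cp_0^n)+o(1).
\]
By Lemma \ref{l.spread}, this is at least $(k+1)h_\mu(f)-o(1)$. The same lemma gives
\[
H(A|B)\longrightarrow H_\mu\big(\cp_{-k}^0\,\big|\,\cp_{-k-L}^{-k-1}\big)=(k+1)h_\mu(f)+\epsilon_L,
\]
where $\epsilon_L\to0$ as $L\to\infty$, because $\cp$ is a generator. By the inequalities of Pinsker and Jensen,
\[
\mathbb E\,\big|\PP(Z\in b\,|\,\Pi)-\PP(Z\in b\,|\,B)\big|\le\sqrt{H(A|B)-H(A|\Pi)}\le\sqrt{\epsilon_L}+o(1).
\]

If $(x,t)$ is blocked and $Z\in a$, then $\PP(Z\in b\,|\,\Pi)=0$. Indeed, otherwise some $x'\in\supp\rho_n$ has the itinerary of $x$ on $[-k-L,t-k-1]$ and satisfies $f^tx'\in b$. Then $d_{[0,t]}(x,x')\le4\delta$ and $f^tx'\in U$, which is excluded. It follows that
\[
\int_a\mu_n\big(b\,\big|\,\cp_{-k-L}^{-k-1}\big)\,d\beta_n\le\sqrt{\epsilon_L}+o(1).
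\]
All the atoms involved have null boundaries for $\mu$ and $\beta$, and atoms of zero $\mu$-measure contribute $o(1)$. Letting $n\to\infty$ gives $\int_a\mu(b\,|\,\cp_{-k-L}^{-k-1})\,d\beta\le\sqrt{\epsilon_L}$. Since $\beta\le\mu$, martingale convergence as $L\to\infty$ proves the claim.

\medskip
By the claim there is a compact set $G\subset G_0\cap\{\gamma=0\}$ with $\mu(G)\ge\beta(G)>0$. Define the compact sets
\[
G_1=U_0\cap W^u_\delta(G)\quad\text{and}\quad G_2=W^u_\eta(G_1).
\]
Let $F$ be a maximal $(n,2\eta)$-separated subset of $f^{-n}G_1$. Since $G\subset W^u_\delta(G_1)$, the balls $B_n(x,\delta+2\eta)$, $x\in F$, cover $f^{-n}G$. The balls $B_n(x,\eta)$, $x\in F$, are disjoint. So \eqref{gibbs} gives
\[
\mu\{x:d_{[-n,0]}(x,G_1)\le\eta\}\ge c\,\mu(G).
\]
These sets decrease to $G_2$ by compactness. Hence $\mu(G_2)>0$.

On the other hand, each $x\in G_2$ is within $\eta$ of $U_0$ and lies in $W^u_{\delta+\eta}(z)$ for some $z\in G\subset a$. Its atom $a'$ of $\cp_{-k}^0$ is thus contained in $U$, and $d_{[-k,0]}\le\delta+3\eta\le4\delta$ on $a\times a'$. So $x\in b$. Also $\gamma(x)=\gamma(z)=0$, by \eqref{past}. But
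\[
\mu(b\cap\{\gamma=0\})=\int_{\{\gamma=0\}}\gamma\,d\mu=0 .
\]
This contradicts $\mu(G_2)>0$.
\end{proof}

The proof used only that $U_0$ is a compact subset of the open set $U$. So the lemma also holds for $f^{-1}$, with $V,V_0$ in place of $U,U_0$.

\begin{proof}[Proof of Proposition \ref{p.cont}]
The sums in question are uniformly bounded, by \eqref{gibbs}. If the proposition fails, then for infinitely many $n$ there are $(2n,\delta)$-separated sets $F_n\subset E_n$ with $\sum_{F_n}w_{2n}\ge e^{-o(n)}$. Let $\PP_n$ be the probability on $F_n$ proportional to $w_{2n}$. For $y\in F_n$ choose $x(y)\in W$ as in Definition \ref{d.En}, and let $\rho_n$ be the law of $x(y)$. By \eqref{sep},
\[
\rho_n(B_n(u,\delta))\le\PP_n(B_n(u,1/2))\le e^{o(n)}w_n(u),\qquad
\PP_n(B_{2n}(u,\delta))\le e^{o(n)}w_{2n}(u).
\]
So $\rho_n$ is spread for $f$, and $f^{2n}_*\PP_n$, taken with index $2n$, is spread for $f^{-1}$.

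Let $\beta_n$ be as in Lemma \ref{l.branch}. Call $(y,s)$ \emph{blocked backwards} if no $y'\in F_n$ has $d_{[s,2n]}(y,y')\le4\delta$ and $f^sy'\in V$. Put
\[
\beta_n'=\frac1{2n}\sum_{s=1}^{2n}f^s_*\big(\PP_n|\{y:(y,s)\text{ is blocked backwards}\}\big).
\]
Pass to a subsequence along which $\beta_n\to\beta$ and $\beta_n'\to\beta'$. Since $\Gamma\subset W^u_\delta(U_0)$ and $f^\tau\Gamma\subset W^s_\delta(V_0)$, Lemma \ref{l.branch} for $f$ and for $f^{-1}$ gives
\begin{equation}\label{null}
\beta(\Gamma)=\beta'(f^\tau\Gamma)=0 .
\end{equation}

Let $O=\{z:d_{[0,\tau]}(z,Q)<\delta\}$, an open neighbourhood of $\Gamma$. Take $n$ large, $y\in F_n$, $x=x(y)$ and $t\in[n/4,n/2]$. By \eqref{hyp},
\begin{equation}\label{middle}
d_{[n/4,3n/4]}(x,y)\le\lambda^{n/4}\le\delta .
\end{equation}
We claim that if $f^tx\in O$, then $(x,t)$ is blocked or $(y,t+\tau)$ is blocked backwards. Otherwise, take the corresponding points $x'\in W$ and $y'\in F_n$, and set
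\[
\tilde x=f^{-t}\langle f^tx',f^{t+\tau}y'\rangle .
\]
Using $x,x'\in W$ for the negative times, we get
\[
d_{(-\infty,t]}(\tilde x,x)\le5\delta,\qquad d_{[t,t+\tau]}(\tilde x,x)\le2\delta,\qquad d_{[t+\tau,2n]}(\tilde x,y)\le5\delta .
\]
With \eqref{middle} this gives \eqref{cont}, contrary to the choice of $x(y)$. The claim follows.

Let $0\le\chi\le1$ be continuous, equal to $1$ on $\Gamma$ and to $0$ outside $O$. By \eqref{middle}, $\chi(f^tx(y))-\chi(f^ty)\to0$ uniformly for $t\in[n/4,n/2]$. So the claim gives
\[
\frac1n\sum_{n/4\le t\le n/2}\int\chi\circ f^t\,d\rho_n\le\int\chi\,d\beta_n+2\int\chi\circ f^{-\tau}\,d\beta_n'+o(1).
\]
Any limit point of $\frac1n\sum_{n/4\le t\le n/2}f^t_*\rho_n$ is invariant, has mass $1/4$, and is at most $\mu$. By ergodicity it equals $\mu/4$. Letting $n\to\infty$, and then letting $\chi$ decrease to the indicator of $\Gamma$, we obtain
\[
\mu(\Gamma)/4\le\beta(\Gamma)+2\beta'(f^\tau\Gamma).
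\]
By \eqref{null}, this contradicts Lemma \ref{l.glue}.
\end{proof}

\section{The inducing domain and its boundary}\label{s.domain}

Fix $p\in V$ and let $W=W^u_\delta(p)$. By \eqref{hyp}, $d_{(-\infty,0]}(x,y)=d(x,y)$ for $x,y\in W$. The inducing domain will be a closed ball of $W$,
\[
\Delta=W^u_r(p),
\]
where $0<r<\delta/2$ is small enough that $\Delta\subset V$. As reference measure we use the outer measure
\[
m(E)=\lim_{N\to\infty}\ \inf\Big\{\sum_iw_{n_i}(x_i):\ E\subset\bigcup_iB_{n_i}(x_i,\delta),\ n_i\ge N\Big\},\qquad E\subset X,
\]
where the covers are finite or countable. The sets $W\cap B_n(x,\delta)$ have diameter at most $\lambda^n$. So $m$ is a metric outer measure on $W$, and hence a Borel measure there.

The role of a boundary layer is played by the orbits which follow $\Delta$ for $j$ steps but not forever:
\[
\partial_j=\{y\in X:d_{[0,j]}(y,\Delta)\le4\delta\}\setminus W^s_{1/8}(\Delta).
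\]
We also put $A(s)=\{x\in W:|d(x,p)-r|\le s\}$.

\begin{Proposition}\label{p.domain}
For Lebesgue almost every small $r$ we have $0<m(\Delta)<\infty$, and there are $C>0$ and $\theta<1$ such that
\[
m(A(s))\le Cs\quad\text{and}\quad m(\partial_j)\le C\theta^j\qquad\text{for all } s>0,\ j\ge0 .
\]
\end{Proposition}

We first record how $m$ behaves under iteration and along stable sets.

\begin{Lemma}\label{l.m}
We have $0<m(X)<\infty$. There is $C>0$ such that, for all $k\ge0$, $x\in X$, $E\subset B_k(x,1/8)$ and $E'\subset X$:
\begin{enumerate}
\item $m(B_k(x,1/2))\le Cw_k(x)$;
\item if $f^kE\subset W^s_{1/8}(E')$, then $m(E)\le Cw_k(x)\,m(E')$;
\item if $E'\subset W^s_{1/8}(f^kE)$, then $w_k(x)\,m(E')\le C\,m(E)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For the first item, apply \eqref{sep} to maximal $(N,\delta)$-separated subsets of $B_k(x,1/2)$. It implies $m(X)<\infty$. The upper Gibbs bound in \eqref{gibbs} implies $m(X)>0$.

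For the second item, cover $E'$ by balls $B_{n_i}(u_i,\delta)$. Then $E$ is covered by the sets $E\cap f^{-k}B_{n_i}(u_i,\delta+1/8)$. If such a set contains a point $y$, it lies in $B_{k+n_i}(y,1/2)$, and $w_{k+n_i}(y)\le Cw_k(x)w_{n_i}(u_i)$. Now use the first item and sum over $i$.

For the third item, cover $E$ by balls $B_{n_i}(u_i,\delta)$ that meet $E$ and have $n_i\ge k$. The balls $B_{n_i-k}(f^ku_i,1/2)$ cover $E'$, and $w_k(x)\,w_{n_i-k}(f^ku_i)\le Cw_{n_i}(u_i)$. Again use the first item and sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.domain}]
Let $k=\tau(r)$. By \eqref{spec}, $X=W^s_r(f^k\Delta)$. Splitting $\Delta$ into finitely many sets of $d_{[0,k]}$-diameter at most $1/8$ and using Lemma \ref{l.m}(3), we get $m(\Delta)>0$. The bound on $m(A(s))$ holds whenever the monotone function $r\mapsto m(W^u_r(p))$ has a finite derivative at $r$. Fix such an $r$.

By Proposition \ref{p.cont} and Lemma \ref{l.m}(1), we have $m(E_n)\le C\theta^n$. By Lemma \ref{l.m}(3) with $k=0$, we have $m(W^s_{1/8}(A(s)))\le Cs$. So it suffices to prove that, for large $j$,
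\begin{equation}\label{incl}
\partial_j\subset W^s_{1/8}\big(A(\lambda^{\lfloor j/2\rfloor})\big)\cup\bigcup_{l\ge0}E_{n_l},\qquad\text{where } n_l=2^lj .
\end{equation}

Let $y\in\partial_j$ belong to none of the sets $E_{n_l}$. Choose $x_0\in\Delta$ with $d_{[0,j]}(x_0,y)\le4\delta$. We construct points $x_l$ such that
\begin{equation}\label{induct}
d_{(-\infty,0]}(x_l,x_0)\le\lambda^{\lfloor j/2\rfloor}\quad\text{and}\quad d_{[0,n_l]}(x_l,y)\le1/8 .
\end{equation}
Suppose that $x_0,\dots,x_l$ have been found. For large $j$ the first inequality gives $x_l\in W$. Since $y\notin E_{n_l}$, there is $x_{l+1}$ with
\[
d_{(-\infty,n_l/2]}(x_{l+1},x_l)\le6\delta\quad\text{and}\quad d_{[n_l/2,\,n_{l+1}]}(x_{l+1},y)\le6\delta .
\]
By \eqref{hyp}, each step $q\le l$ satisfies
\begin{equation}\label{move}
d(f^ix_{q+1},f^ix_q)\le6\delta\lambda^{\lfloor n_q/2\rfloor-i}\quad\text{for }i\le n_q/2 .
\end{equation}
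The integers $\lfloor n_q/2\rfloor$ are distinct and $6\delta/(1-\lambda)=0.06$. Summing \eqref{move} gives the first inequality of \eqref{induct} for $l+1$.

For the second, let $0\le i\le n_{l+1}$. Let $l'\le l+1$ be the largest index such that $l'=0$ or $n_{l'-1}/2\le i$. Then $i\le n_{l'}$, and so $d(f^ix_{l'},f^iy)\le6\delta$. Inequality \eqref{move} applies to every $q$ with $l'\le q\le l$. Hence $d(f^ix_{l+1},f^iy)\le6\delta+0.06<1/8$, which completes the induction.

Let $x$ be a limit point of $(x_l)$. Then $x\in W$, $d(x,p)\le r+\lambda^{\lfloor j/2\rfloor}$ and $y\in W^s_{1/8}(x)$. Since $y\in\partial_j$, we have $x\notin\Delta$. Thus $x\in A(\lambda^{\lfloor j/2\rfloor})$, which proves \eqref{incl}.
\end{proof}

We fix $r$ as in Proposition \ref{p.domain}. Given countably many potentials, we choose one $r$ that works for all of them. No other choice in the construction of the inducing scheme depends on the potential.

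\section{Markov structure and return times}\label{s.markov}

We now prove Theorem \ref{t.tower}. Subsection \ref{s.algo} describes the algorithm, and Subsection \ref{s.dist} shows that it yields an inducing scheme. The satellites are estimated in Subsection \ref{s.sat}. The tail estimate and the lift of $\mu$ are obtained in Subsection \ref{s.tail}.

\subsection{The selection algorithm}\label{s.algo}
We first place a copy of $\Delta$ near every point and at every scale. Let $0<\eta\le\delta$ be smaller than the radius of $U_0$, and put $\tau'=\tau(\eta)$ and $T=\tau'+\tau$. Let $x\in\Delta$ and $n\ge1$. By \eqref{spec} we may choose $u\in W^u_\eta(f^nx)$ with $f^{\tau'}u\in U_0$. Define
\[
g(\xi)=f^{-n-\tau'}\langle f^{\tau'}u,\xi\rangle\quad\text{for }\xi\in\Delta .
\]
We call $D_{n,x}=g(\Delta)$ a \emph{candidate}, with return time $R=n+T$. By Lemma \ref{l.glue}, for all $\xi,\xi'\in\Delta$,
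\begin{equation}\label{cand}
d_{(-\infty,n]}(g\xi,x)\le2\delta,\qquad d_{(-\infty,R]}(g\xi,g\xi')\le2\delta,\qquad f^R(g\xi)\in W^s_\delta(\xi).
\end{equation}
The map $g$ is continuous, so $D_{n,x}$ is compact. It is injective, because $g\xi=g\xi'$ implies $d_\ZZ(\xi,\xi')\le2\delta$. By \eqref{hyp} and the first inequality in \eqref{cand},
\begin{equation}\label{inside}
d(x,p)\le r-\lambda^n\quad\Longrightarrow\quad D_{n,x}\subset\Delta .
\end{equation}

Set $\Delta_0=\Delta$. At step $n\ge1$, take a finite set $Z_n\subset\Delta$ such that the balls $B_n(x,\delta)$, $x\in Z_n$, cover $\Delta$. Among the candidates $D_{n,x}$, $x\in Z_n$, that are contained in $\Delta_{n-1}$, select a maximal pairwise disjoint family $\cu_n$. Put
\[
\Delta_n=\Delta_{n-1}\setminus\bigcup_{D\in\cu_n}D .
\]
For $D\in\cu_k$ and $n\ge k$, the \emph{$n$-satellite} of $D$ is
\[
\mathcal S_n(D)=\{y\in\Delta\setminus D:\ d_{(-\infty,n]}(y,z)\le3\delta\text{ for some }z\in D\}.
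\]

\begin{Lemma}\label{l.cover}
For every $n\ge1$,
\[
\Delta_n\subset A(2\lambda^n)\cup\bigcup_{k=1}^n\bigcup_{D\in\cu_k}\mathcal S_n(D).
\]
\end{Lemma}

\begin{proof}
Let $y\in\Delta_n$, and choose $x\in Z_n$ with $y\in B_n(x,\delta)$. Both points lie in $W$, so $d_{(-\infty,n]}(x,y)\le\delta$ and $d(x,y)\le\lambda^n$. If $D_{n,x}\not\subset\Delta$, then $y\in A(2\lambda^n)$ by \eqref{inside}. Otherwise, by maximality, $D_{n,x}$ meets some $D\in\cu_k$ with $k\le n$, possibly itself. Since $y\notin D$, the first inequality in \eqref{cand} gives $y\in\mathcal S_n(D)$.
\end{proof}

\subsection{Shadowing and bounded distortion}\label{s.dist}
Index the selected candidates by a set $I$. Write them as $D_i=g_i(\Delta)$, with return times $R_i$. For a word $\mathbf i=i_0\dots i_{k-1}$ put $g_{\mathbf i}=g_{i_0}\circ\dots\circ g_{i_{k-1}}$ and $t_j=R_{i_0}+\dots+R_{i_{j-1}}$.

Given $\xi\in\Delta$, let $\xi_k=\xi$ and $\xi_j=g_{i_j}\xi_{j+1}$. The last relation in \eqref{cand} and \eqref{hyp} give
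\begin{equation}\label{stable}
d_{[0,\infty)}(f^{t_j}g_{\mathbf i}\xi,\ \xi_j)\le\sum_{l=1}^j\delta\lambda^{t_j-t_l}\le0.01\qquad(0\le j\le k).
\end{equation}
With the second relation in \eqref{cand}, this implies
\begin{equation}\label{shadow}
d_{[0,R_{i_j}]}(f^{t_j}g_{\mathbf i}\xi,\ g_{i_j}p)\le0.03\qquad(0\le j<k).
\end{equation}
In particular $g_{\mathbf i}\Delta\subset B_{t_k}(g_{\mathbf i}p,1/8)$. By Lemma \ref{l.m} and \eqref{stable} with $j=k$,
\begin{equation}\label{dist}
C^{-1}w_{t_k}(g_{\mathbf i}p)\,m(E)\le m(g_{\mathbf i}E)\le Cw_{t_k}(g_{\mathbf i}p)\,m(E)\quad\text{for all }E\subset\Delta,
\end{equation}
where $C$ does not depend on the word.

By \eqref{shadow}, every finite concatenation of the orbit segments $g_ip,\dots,f^{R_i}g_ip$ is $0.03$-shadowed by a true orbit. By compactness, the same is true of the bi-infinite concatenation given by any $\omega\in I^\ZZ$. The shadowing orbit is unique, by \eqref{hyp}. Let $\pi\omega$ be its point at the start of the segment $\omega_0$. Then $f^{R(\omega)}(\pi\omega)=\pi(\sigma\omega)$, and property ii) of Definition \ref{d.gmy} holds.

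The compact sets $g_{\omega_0\dots\omega_{k-1}}\Delta$ are nested and have diameter at most $\lambda^{t_k}$. They intersect in a single point $\pi^+\omega\in D_{\omega_0}$. By \eqref{shadow},
\begin{equation}\label{plus}
\pi\omega\in W^s_{1/8}(\pi^+\omega).
\end{equation}
If $\pi\omega=\pi\omega'$, then $d_\ZZ(\pi^+\omega,\pi^+\omega')\le1/4$, so $\pi^+\omega=\pi^+\omega'$. The sets $D_i$ are disjoint, so $\omega_0=\omega_0'$. This proves property i), and we have an inducing scheme.

\subsection{The size of the satellites}\label{s.sat}
The next estimate takes the place of the annulus estimate in \cite{ADL}.

\begin{Proposition}\label{p.sat}
There are $C>0$ and $\theta<1$ such that $m(\mathcal S_n(D))\le C\theta^{n-k}m(D)$ for all $D\in\cu_k$ and $n\ge k$.
\end{Proposition}

\begin{proof}
Write $D=g(\Delta)$ and $R=k+T$. By \eqref{dist}, we have $m(D)\asymp w_R(gp)\asymp w_k(gp)$. If $n<R$, then $\mathcal S_n(D)\subset B_k(gp,5\delta)$, and the bound follows from Lemma \ref{l.m}(1).

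Suppose that $j=n-R\ge0$. Let $y\in\mathcal S_n(D)$, and choose $\xi\in\Delta$ with $d_{(-\infty,n]}(y,g\xi)\le3\delta$. By \eqref{cand}, we have $y\in B_R(gp,5\delta)$ and $d_{[0,j]}(f^Ry,\xi)\le4\delta$. If $f^Ry\in W^s_{1/8}(\xi')$ for some $\xi'\in\Delta$, then
\[
d_{(-\infty,R]}(y,g\xi')\le5\delta\quad\text{and}\quad d_{[R,\infty)}(y,g\xi')\le1/8+\delta .
\]
This forces $y=g\xi'\in D$, which is false. Therefore $f^R\mathcal S_n(D)\subset\partial_j$. Lemma \ref{l.m}(2) and Proposition \ref{p.domain} now give
\[
m(\mathcal S_n(D))\le Cw_R(gp)\,m(\partial_j)\le C\theta^{n-k}m(D).\qedhere
\]
\end{proof}

\subsection{Exponential tails and the lift}\label{s.tail}

\begin{Proposition}\label{p.tail}
There are $C>0$ and $\theta<1$ such that $m(\Delta_n)\le C\theta^n$ for all $n$.
\end{Proposition}

\begin{proof}
Let $a_n=m(\Delta_n)$. The selected sets are disjoint Borel subsets of $W$, so $\sum_{D\in\cu_k}m(D)=a_{k-1}-a_k$. By Lemma \ref{l.cover} and Propositions \ref{p.domain} and \ref{p.sat},
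\[
a_n\le C\theta^n+C\sum_{k=1}^n(a_{k-1}-a_k)\,\theta^{n-k}.
\]
For $1<z\le\theta^{-1/2}$ put $\Sigma_N=\sum_{n=1}^Na_nz^n$. Multiply the last inequality by $z^n$, sum over $n$, and then sum by parts. This gives
\[
\Sigma_N\le C_1\Big(1+\sum_{k=1}^N(a_{k-1}-a_k)z^k\Big)\le C_1\big(1+a_0z+(z-1)\Sigma_N\big),
\]
where $C_1$ depends neither on $N$ nor on $z$. Choose $z>1$ with $C_1(z-1)\le1/2$. Then $\Sigma_N$ is bounded in $N$, and so $a_n\le Cz^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tower}]
By Proposition \ref{p.tail}, the sets $D_i$ cover $\Delta$ up to an $m$-null set. By \eqref{dist}, the maps $g_{\mathbf i}$ preserve null sets. So $m$-almost every point of $\Delta$ equals $\pi^+\omega$ for a unique itinerary $\omega\in I^\NN$. Let $\nu_0$ be the law of this itinerary under the normalized restriction of $m$ to $\Delta$. By \eqref{dist}, \eqref{plus} and \eqref{gibbs}, for every $\omega\in I^\ZZ$,
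\[
\nu_0[\omega_0\dots\omega_{k-1}]=\frac{m(g_{\omega_0\dots\omega_{k-1}}\Delta)}{m(\Delta)}\asymp w_{t_k}(\pi\omega).
\]
So $\nu_0$ satisfies \eqref{quasi}. Summing over the first word gives $C^{-1}\nu_0\le\sigma^k_*\nu_0\le C\nu_0$ for all $k$. Take a weak limit in $L^2(\nu_0)$ of the densities of $\frac1n\sum_{k<n}\sigma^k_*\nu_0$. It defines an invariant probability $\nu$ with $C^{-1}\nu_0\le\nu\le C\nu_0$, which we extend to $I^\ZZ$. This measure satisfies iii), and
\[
\nu\{R>n+T\}\le C\,m(\Delta_n)\le C\theta^n .
\]
We have thus obtained a GMY structure for $\varphi$ with exponential tails.

It remains to show that the right-hand side $\mu'$ of \eqref{lift} equals $\mu$. We saw after \eqref{quasi} that i) and iii) make $\nu$ ergodic, so $\mu'$ is ergodic. Since $\pi_*\nu\le C\mu'$, the ergodic theorem gives
\[
\frac1n\sum_{t=0}^{n-1}f^t_*\pi_*\nu\longrightarrow\mu' .
\]
By \eqref{plus} and Lemma \ref{l.m}(1),
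\[
\pi_*\nu(B_n(x,\delta))\le C\,m(B_n(x,1/2))\le Cw_n(x).
\]
So the constant sequence $\pi_*\nu$ is spread, and by Lemma \ref{l.spread} the same averages converge to $\mu$. Hence $\mu'=\mu$.

The inducing scheme depends on $\varphi$ only through the radius $r$. The choice made at the end of Section \ref{s.domain} therefore gives the last assertion of the theorem.
\end{proof}

\end{document}
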